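\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\smallskip\noindent{\it #1: \ }}{\hfill$\square$\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\oK}{\overline{\mathcal{K}}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}

\title{Veronese syzygies via the girth of a polarized variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

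\begin{document}
\maketitle

\begin{abstract}
Ottaviani and Paoletti conjectured that the $d$-th Veronese embedding of
$\PP^n$ satisfies property $N_{3d-3}$. We prove this for every $n$ and all $d$
that are large enough in terms of $n$. For an arbitrary smooth complex
projective variety of dimension at least two with an ample line bundle $A$, we
show that the resolution of the embedding by $dA+P$ is linear for
$(\gamma+o(1))d$ steps, where $\gamma$ is the least $A$-degree of a curve $E$
with $H^1(\cO_E)\neq 0$. It follows that Mukai's conjecture holds for all large
$p$ whenever $\gamma\geq 2$. The proofs locate the first nonlinear shift by
deleting the coordinates of the embedding in layers, one copy of a general
hypersurface at a time.
\end{abstract}

\section{Introduction}
This paper determines for how many steps the minimal free resolution of a very
positive embedding stays linear. The answer is exact for projective spaces and
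asymptotic for all other varieties.

We work over $\C$ and write line bundles additively. Let $X$ be a smooth
irreducible projective variety of dimension $n\geq 2$, and let $L$ be a very
ample line bundle on it. The section ring $R=\bigoplus_{q\geq 0}H^0(X,qL)$ is a
module over $S=\Sym H^0(X,L)$. Its {\bf Betti numbers} and {\bf maximal shifts}
are
\[
\beta_{i,j}=\dim \mathrm{Tor}_i^S(R,\C)_j,
\qquad M_i=\max\{j : \beta_{i,j}\neq 0\}.
\]
One says that $L$ has {\bf property $N_p$} if $M_0=0$ and $M_i\leq i+1$ for
$1\leq i\leq p$. The supremum of such $p$ is the {\bf Green--Lazarsfeld index}
of $L$, written $\ind(L)$. For Veronese embeddings its value is predicted by the
following conjecture from \cite{OP}.

\begin{conjecture}\label{OP-conj}
If $n\geq 2$ and $d\geq 3$, then $\ind(\cO_{\PP^n}(d))=3d-3$.
\end{conjecture}

Ottaviani and Paoletti proved that the index is at most $3d-3$. Equality is
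known for $n=2$ (see \cite{Birk,OP}) and for $d=3$ \cite{Vu}. For arbitrary $n$
and $d$, Green \cite{Green} showed that the index is at least $d$, and Bruns,
Conca, and R\"omer \cite{BCR} raised this to $d+1$. Our first result leaves only
finitely many degrees undecided in each dimension.

\begin{theorem}\label{veronese}
For every $n\geq 2$ there is an integer $d(n)$ such that
$\ind(\cO_{\PP^n}(d))=3d-3$ for all $d\geq d(n)$.
\end{theorem}

Now let $X$ be arbitrary. Fix an ample line bundle $A$ and any line bundle $P$,
and put $L_d=dA+P$. By the work of Ein and Lazarsfeld \cite{EL93,EL12}, the index
of $L_d$ is eventually bounded above and below by positive multiples of $d$.
Park \cite{Park} obtained the correct order of vanishing in the higher rows of
the Betti table as well. These results do not say whether $\ind(L_d)/d$
converges, or what geometry would govern the limit.

Face rings suggest an analogy. Novik and Swartz \cite[Theorem 1.3]{NS} showed that
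the jumps in the minimal shifts of a Cohen--Macaulay face ring are determined by
the numbers of vertices whose deletion destroys the Cohen--Macaulay property of
the skeleta. For Gorenstein complexes they read off the maximal shifts in the
same way by duality \cite[Lemma 5.1]{NS}. The principle is that a jump in the
shifts records the size of a smallest homological obstruction, and that this
obstruction can be reached by deleting vertices. For instance, the face ring of
a flag complex satisfies $N_p$ exactly when its graph has no induced cycle of
length between $4$ and $p+2$ \cite[Theorem 2.1]{EGHP}.

We prove a similar statement for varieties, with curves in the role of cycles. By a
{\bf curve} we mean a closed subscheme of pure dimension one without embedded
points. It may be reducible or nonreduced.

\begin{definition}\label{girth}
The {\bf girth} of $(X,A)$ is
\[
\gamma(X,A)=\min\{A\cdot E \,:\, E\subset X \mbox{ is a curve with }
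H^1(E,\cO_E)\neq 0\}.
\]
\end{definition}

The girth of $(\PP^n,\cO(1))$ is $3$, and it is attained by plane cubics. If $X$
contains no rational curves, for example if $X$ is an abelian variety, then the
girth is the least degree of a curve on $X$.

\begin{theorem}\label{limit}
For all $X$, $A$, and $P$ as above,
\[
\lim_{d\to\infty}\frac{\ind(L_d)}{d}=\gamma(X,A).
\]
\end{theorem}

Mukai's conjecture, in its usual extension from surfaces to all dimensions,
predicts that $K_X+dA$ satisfies $N_p$ for $d\geq n+p+2$. This is known when $A$
is very ample \cite{EL93}, when $A$ is globally generated \cite{LP}, and when $X$
is an abelian variety \cite{Pareschi}. A curve of degree one is integral, so
Theorem \ref{limit} has the following consequence, in which $A$ need not have
any sections.

\begin{corollary}\label{mukai}
Suppose that every integral curve $E\subset X$ with $A\cdot E=1$ is isomorphic to
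$\PP^1$. Then there is a $p_0=p_0(X,A)$ such that $K_X+dA$ satisfies $N_p$
whenever $d\geq p\geq p_0$.
\end{corollary}

For the proofs, we sort the sections of $L_d$ into layers by
their order of vanishing along a hypersurface $D$. A syzygy of order $O(d)$ is
spread over a number of layers proportional to $d$, so many layers carry only a
bounded part of it. Two facts then do the work. The first is that layers can be
deleted without losing cohomology (Lemma \ref{deletion}). For this $D$ must have
large Seshadri constants at all of its points, so even in $\PP^n$ we use a
general hypersurface of high degree in place of a hyperplane. The second is that
a cohomology class which survives many small layers forces nonzero cohomology on
a curve of small degree (Lemma \ref{nilpotence}). Deleting layers loosely parallels
the deletion of vertices in \cite{NS}; no theorem about face rings enters the proofs.

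Section 2 collects what we need on kernel bundles and curves. Section 3
constructs the hypersurface $D$. Section 4 introduces the layers and proves the
main vanishing theorem. Theorems \ref{limit} and \ref{veronese} are deduced from
it in Section 5.

\section{Kernel bundles and curves}
For a globally generated line bundle $L$ on a projective variety, let $\cK_L$ be
the kernel of the evaluation map $H^0(L)\otimes\cO\to L$. There are exact
sequences
\begin{equation}\label{koszul}
0\to \Lambda^m\cK_L\to \Lambda^mH^0(L)\otimes\cO\to
\Lambda^{m-1}\cK_L\otimes L\to 0 .
\end{equation}
In particular, every $\Lambda^j\cK_L\otimes L$ is globally generated.

\begin{lemma}\label{criterion}
Fix $c>0$. Let $d$ be sufficiently large and let $p\leq cd$. If
$H^1(X,\Lambda^j\cK_{L_d}\otimes L_d)=0$ for all $j\leq p+1$, then $L_d$
satisfies $N_p$.
\end{lemma}
\begin{proof}
Since $H^1(L_d)=0$, the sequences (\ref{koszul}) give the standard formula
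$\beta_{i,i+2}=h^1(\Lambda^{i+1}\cK_{L_d}\otimes L_d)$; see \cite{EL93}. Park's
theorem \cite{Park} says that for $3\leq q\leq n+1$ there is a constant $C>0$ with
$\beta_{i,i+q}=0$ for $i\leq Cd^{q-1}$ and $d\gg0$. For $q\geq n+2$ and $d\gg0$,
all $\beta_{i,i+q}$ vanish by Castelnuovo--Mumford regularity.
\end{proof}

The next lemma is our means of counting the ``vertices'' of a subscheme.

\begin{lemma}\label{count}
Let $Z$ be a closed subscheme, and let $\alpha$ be a nonzero linear functional on
$\Lambda^mH^0(L)$. If the induced map $\Lambda^m\cK_L|_Z\to\cO_Z$ is zero, then
the restriction map $H^0(L)\to H^0(L|_Z)$ has rank at most $m$.
\end{lemma}
\begin{proof}
By (\ref{koszul}), for all $w_0,\ldots,w_m\in H^0(L)$ the section
\[
\sum_{l=0}^m(-1)^l\,
\alpha(w_0\wedge\cdots\wedge\widehat{w_l}\wedge\cdots\wedge w_m)\,w_l
\]
vanishes on $Z$. Fix $w_1,\ldots,w_m$ with
$\alpha(w_1\wedge\cdots\wedge w_m)\neq0$. Then the restriction of every $w_0$ lies
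in the span of their restrictions.
\end{proof}

We also record three elementary facts about curves.

\begin{lemma}\label{curves}
Let $E\subset\PP^N$ be a curve, and let $h_E$ be its Hilbert function.
\begin{enumerate}
\item If $\deg E\geq e$, then $h_E(k)\geq e(k+1)-\binom e2$ for all $k\geq0$.
\item If $\deg E\leq 3$, $H^0(\cO_E)=\C$, and $H^1(\cO_E)\neq0$, then $E$ is a
plane cubic.
\item Let $\cF,\cF'$ be vector bundles on $E$. If $H^1(\cF)=0$ and $\cF'$ is
globally generated outside a finite set, then $H^1(\cF\otimes\cF')=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be a general hyperplane section of $E$. It has length $\deg E$, and
$h_E(i)-h_E(i-1)\geq h_Z(i)\geq\min(i+1,\deg E)$. Summing over $0\leq i\leq k$
gives Part 1.

For Part 2, note that $H^1(\cO_E(i-1))\to H^1(\cO_E(i))$ is injective whenever
$h_Z(i)=\deg E$. These groups vanish for large $i$, so $h_Z(i)<\deg E$ for some
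$i\geq1$. This forces $\deg E=3$ and $h_Z(1)=2$. As $H^0(\cO_E)=\C$, we get
$h_E(1)\leq h_Z(1)+1=3$. Thus $E$ is a curve of degree three in a plane.

In Part 3, a direct sum of copies of $\cF$ maps to $\cF\otimes\cF'$ with cokernel
of finite length, and $H^1$ is right exact on a one-dimensional scheme.
\end{proof}

\section{Hypersurfaces with large Seshadri constants}
Here we produce a hypersurface on which long tensor products of kernel bundles
have no higher cohomology. Let $H$ be a very ample line bundle on $X$. Degrees
and forms refer to the embedding by $H$.

\begin{lemma}\label{seshadri}
Let $C$ be a positive integer. If $k$ is sufficiently large and $D\in|kH|$ is
general, then $H\cdot\Gamma\geq C\mult_x\Gamma$ for every integral curve
$\Gamma\subset D$ and every point $x\in\Gamma$.
\end{lemma}
\begin{proof}
We define integers $b_n,b_{n-1},\ldots,b_0$ independent of $k$, starting with
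$b_n=\deg X$. Suppose that $r\geq1$ and $b_r$ is defined. Consider the pairs
$(Y,x)$, where $Y\subseteq X$ is an integral subvariety of dimension $r$ and degree
at most $b_r$, and $x\in Y$. They form a bounded family. Let $N$ exceed its
dimension.

Only finitely many Hilbert functions $h_Y$ occur in this family, so
$h_Y(i)-h_Y(i-N)=O(i^{r-1})$ uniformly in $Y$. We can therefore choose $a$ such
that
\[
h_Y(Ca-1)-h_Y(Ca-1-N)<\binom{a+r}{r} \qquad\mbox{for all } Y.
\]
Put $b_{r-1}=ab_r$. For a given pair $(Y,x)$, trivialize $H$ near $x$ by a linear
form and set
\[
Q=\cO_{Y,x}/\mm_x^{Ca},\qquad
\Sigma=\Bigl\{g\in Q : \dim Q/gQ\geq\binom{a+r}{r}\Bigr\}.
\]
The set $\Sigma$ is a closed cone, possibly empty. Forms of degree $Ca-1$ map onto
$Q$. Hence, by the choice of $a$, no nonzero form of degree $N$ on $Y$ maps into
$\Sigma$. The forms of degree $N$ on $Y$ make up a vector space of dimension
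greater than $N$, so $\Sigma$ is empty or has codimension greater than $N$.

For $k\geq Ca$ the map $H^0(X,kH)\to Q$ is onto. A dimension count now shows that
for large $k$ a general $s\in H^0(X,kH)$ maps outside $\Sigma$, for all $r$ and
all pairs $(Y,x)$ at once. Let $D=\{s=0\}$.

Suppose that $\Gamma\subset D$ satisfies $H\cdot\Gamma<C\mult_x\Gamma$ and lies in
one of the $r$-dimensional varieties $Y$ above. Since
$h_Y(a)\geq\binom{a+r}{r}>\dim Q/sQ$, some nonzero form $f$ of degree $a$ on $Y$
belongs to $(s)+\mm_x^{Ca}$. Its restriction to $\Gamma$ belongs to $\mm_x^{Ca}$.
If this restriction were nonzero, we would have
$aH\cdot\Gamma\geq Ca\mult_x\Gamma$. So $\Gamma$ lies in a component of
$Y\cap\{f=0\}$, which has dimension $r-1$ and degree at most $b_{r-1}$. Starting
from $Y=X$, we find after $n$ steps that $\Gamma$ lies in a point, a
contradiction.
\end{proof}

Passing from Seshadri constants to syzygies by way of the diagonal is a known
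technique; compare \cite{HT,LPP}. We need a version that is uniform in the number
of factors.

\begin{lemma}\label{vanishing}
Let $D\subset X$ be a smooth irreducible divisor and let $\delta>0$ be rational.
Suppose that $H\cdot\Gamma\geq(n/\delta)\mult_x\Gamma$ for all integral curves
$\Gamma\subset D$ and all $x\in\Gamma$. Then there is a line bundle $G$ on $D$ such
that
\[
H^i(D,\cK_{G_1}\otimes\cdots\otimes\cK_{G_j}\otimes F)=0
\qquad\mbox{for all } i>0,
\]
whenever $j\geq0$ and $G_1,\ldots,G_j,F$ are line bundles on $D$ with every
$G_l-G$ nef and $F-K_D-j\delta H$ ample.
\end{lemma}
\begin{proof}
Let $Y$ be the blow-up of $D\times D$ along the diagonal, with exceptional divisor
$T$. The projections $p_1,p_2:Y\to D$ are smooth, and their fibers are the
blow-ups of $D$ at points. By hypothesis $\delta p_1^*H-nT$ is nef on the fibers
of $p_2$, so $\delta p_1^*H-(n-1)T$ is ample on them. Choose $G$ so positive that
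\[
\delta p_1^*H+p_2^*(G-K_D)-(n-1)T
\]
is ample and $G-K_D-nH$ is nef. Then each $G_l$ is globally generated and has no
higher cohomology. It follows that $Rp_{1*}(p_2^*G_l-T)=\cK_{G_l}$.

Let $Y_j$ be the fiber product of $j$ copies of $p_1:Y\to D$. It is smooth. Write
$q_0:Y_j\to D$ for the structure map, and $q_l$ and $T_l$ for the map $p_2$ and the
divisor $T$ of the $l$-th copy. By the K\"unneth formula, the group in the
statement is the $i$-th cohomology of the line bundle
$\mathcal{L}=q_0^*F+\sum_{l=1}^j(q_l^*G_l-T_l)$. We have
$K_{Y_j}=q_0^*K_D+\sum_{l=1}^j(q_l^*K_D+(n-2)T_l)$, and so
\[
\mathcal{L}-K_{Y_j}=q_0^*(F-K_D-j\delta H)+
\sum_{l=1}^j\bigl(\delta q_0^*H+q_l^*(G_l-K_D)-(n-1)T_l\bigr).
\]
This class is ample, being the restriction of an ample class on $D\times Y^j$.
Kodaira vanishing finishes the proof.
\end{proof}

\section{Layers}
The following data are fixed in this section: a very ample line bundle $H$, a
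positive integer $e$, a smooth divisor $D=\{s=0\}\in|kH|$ that satisfies Lemma
\ref{seshadri} with $C=n(2e+1)$, and an integer $\mu$ with $0\leq\mu\leq ek$. Lemma
\ref{vanishing} applies with $\delta=1/(2e+1)$ and provides a line bundle $G$.
Observe that
\begin{equation}\label{half}
\delta\,(\mu+1/2)\leq k/2 .
\end{equation}

We also fix a line bundle $B$ on $X$. For $i\geq0$ put $B_i=B+iD$ and
$W_i=H^0(D,B_i|_D)$. We require the following.
\begin{itemize}
\item[(B1)] The bundles $B-D$ and $B|_D-G$ are nef. For all $i\geq0$, the bundle
$B_i$ is globally generated and $H^1(X,B_i-D)=0$.
\item[(B2)] The map $W_0\to H^0(B|_\xi)$ is onto for every subscheme
$\xi\subset D$ of length at most $\mu+1$.
\item[(B3)] For $m\leq\mu$ and $i\geq0$, the space $\Lambda^mW_i$ is spanned by the
elements $\sigma w_1\wedge\cdots\wedge\sigma w_m$ with $\sigma\in H^0(\cO_D(iD))$
and $w_l\in W_0$.
\end{itemize}

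These conditions hold for $B=L_d$ when $d$ is large. For (B1) and (B2) this is
standard. For (B3), let $D^{(m)}$ be the symmetric product. Let $\mathcal{A}$ be
the anti-invariant part of the direct image of $(B|_D)^{\boxtimes m}$ on $D^{(m)}$,
and let $\Theta$ be the ample and globally generated line bundle to which
$\cO_D(D)^{\boxtimes m}$ descends. Then
$H^0(\mathcal{A}\otimes\Theta^{\otimes i})=\Lambda^mW_i$, and
$H^0(\Theta^{\otimes i})$ is spanned by the powers $\sigma^{\boxtimes m}$. For large
$d$ the sheaf $\mathcal{A}$ is $0$-regular with respect to $\Theta$, by Serre
vanishing. Mumford's theorem then shows that
$H^0(\mathcal{A})\otimes H^0(\Theta^{\otimes i})\to
H^0(\mathcal{A}\otimes\Theta^{\otimes i})$ is onto, which is (B3).

Let $\oK_i$ denote the kernel bundle of $B_i|_D$ on $D$. On $X$ define
\[
\cN_i=\ker\bigl(W_i\otimes\cO_X\to B_i|_D\bigr),\qquad
\cP_{i,m}=\Lambda^m\cN_i\otimes\cO_X(D).
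\]
We call $\cP_{i,m}$ a {\bf layer of size $m$}. It is {\bf small} if $m\leq\mu$.

Near a point of $D$ there is a frame $v_0,v_1,\ldots$ of $W_i\otimes\cO_X$ such that
$sv_0,v_1,\ldots$ is a frame of $\cN_i$. So $\cP_{i,m}$ is a vector bundle. It has a
local frame consisting of the exterior monomials $v_I$ with $0\in I$ and the
elements $s^{-1}v_I$ with $0\notin I$, where $|I|=m$. This gives exact sequences
\begin{gather}
0\to\Lambda^mW_i\otimes\cO_X\to\cP_{i,m}\to
\Lambda^m\oK_i\otimes\cO_D(D)\to0,\label{layer}\\
0\to\Lambda^{m-1}\oK_i\otimes B_i\to\cP_{i,m}|_D\to
\Lambda^m\oK_i\otimes\cO_D(D)\to0.\label{layerD}
\end{gather}
It also shows that
\begin{equation}\label{dies}
\mbox{the composite }\ \Lambda^m\oK_i\to\Lambda^mW_i\otimes\cO_D\to\cP_{i,m}|_D
\ \mbox{ is zero.}
\end{equation}
By (\ref{layer}), elements of $\Lambda^mW_i$ are global sections of $\cP_{i,m}$, and
they generate it away from $D$.

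Multiplication by $s$ and condition (B1) yield exact sequences
$0\to\cK_{B_{i-1}}\to\cK_{B_i}\to\cN_i\to0$. Put
$\cG_{j}=\Lambda^{j}\cK_B\otimes B$. Then $\Lambda^j\cK_{B_t}\otimes B_t$ has a
filtration whose quotients are the bundles
\begin{equation}\label{pieces}
\cG_{j_0}\otimes\cP_{1,m_1}\otimes\cdots\otimes\cP_{t,m_t},
\qquad j_0+m_1+\cdots+m_t=j.
\end{equation}

\begin{definition}
A {\bf test curve} is a curve $E\subset X$ such that $E\cap D$ is finite,
$H^0(\cO_E)=\C$, and the map $H^0(\cO_X(D))\to H^0(\cO_E(D))$ has rank at most
$\mu+1$. A vector bundle $\cF$ on $X$ is {\bf good} if $H^1(E,\cF|_E)=0$ for every
test curve $E$.
\end{definition}

Both of our main theorems follow from the next statement.

\begin{theorem}\label{main}
There is a $t_0$, depending only on the fixed data, with the following property.
Let $t\geq t_0$ and $m_1+\cdots+m_t\leq t(\mu+1/2)$. Suppose that $\cG_{j_0}$ is
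good, or that $\cP_{0,m_l}$ is small and good for some $l$. Then
\[
H^1(X,\cG_{j_0}\otimes\cP_{1,m_1}\otimes\cdots\otimes\cP_{t,m_t})=0.
\]
\end{theorem}

Its proof rests on two lemmas. The first allows us to delete a layer.

\begin{lemma}\label{deletion}
There is an integer $u\geq1$ with the following property. Let $t\geq u$, let
$j_0,i_1,\ldots,i_t\geq0$ be arbitrary, and let $m_1+\cdots+m_t\leq t(\mu+1/2)$. Put
$\cF=\cG_{j_0}\otimes\bigotimes_{l<t}\cP_{i_l,m_l}$. Then the map
\[
H^1(X,\cF)\otimes\Lambda^{m_t}W_{i_t}\to H^1(X,\cF\otimes\cP_{i_t,m_t})
\]
is onto.
\end{lemma}
\begin{proof}
By (\ref{layer}) it is enough to show that $H^1$ vanishes for the bundle
$\cF|_D\otimes\Lambda^{m_t}\oK_{i_t}\otimes\cO_D(D)$. Let $\rho$ be the rank of
$\cK_B$. The restriction $\cK_B|_D$ is an extension of $\oK_0$ by a trivial bundle.
Together with (\ref{layerD}), this gives our bundle a filtration whose quotients
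are direct summands of bundles of the form
\[
\oK_{a_1}\otimes\cdots\otimes\oK_{a_j}\otimes F,
\qquad j\leq\rho+t(\mu+1/2).
\]
Here $F$ is the sum of $B$ and $t$ further line bundles, each equal to $D$ or to
some $B_i$. So $F-B-tD$ is nef by (B1). In view of (\ref{half}), the class
$F-K_D-j\delta H$ is the sum of a nef class and $B-K_D+(tk/2-\delta\rho)H$. The
latter is ample on $D$ once $t$ is large, and then Lemma \ref{vanishing} applies.
\end{proof}

The second lemma is where curves appear.

\begin{lemma}\label{nilpotence}
Let $\cF$ be a good vector bundle, let $m\leq\mu$, and let
$0\neq a\in\Lambda^mW_0$. For all large $\nu$, tensoring with $a^{\otimes\nu}$
induces the zero map
\[
H^1(X,\cF)\to H^1(X,\cF\otimes\cP_{0,m}^{\otimes\nu}).
\]
\end{lemma}
\begin{proof}
Write $\cP=\cP_{0,m}$. Let $\pi:\PP(\cP)\to X$ be the bundle of one-dimensional
quotients. We regard $a$ as a section of $\cO(1)$ and let $U$ be the open set where
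it does not vanish. Then
\[
H^1(U,\pi^*\cF)=\varinjlim_\nu H^1(X,\cF\otimes\Sym^\nu\cP),
\]
where the transition maps are multiplication by $a$. The space $H^1(X,\cF)$ is
finite-dimensional, and $a^{\otimes\nu}$ is a section of the direct summand
$\Sym^\nu\cP$ of $\cP^{\otimes\nu}$. It therefore suffices to prove that
$H^1(U,\pi^*\cF)=0$. We do this in three steps.

\smallskip\noindent{\it Step 1: $U$ is proper over an affine space.}
By Lemma \ref{vanishing} and (\ref{half}), for large $\nu$ the bundle
$\oK_0^{\otimes m\nu}\otimes\cO_D(\nu D-H)$ is $0$-regular with respect to $H$, and
hence globally generated. Consequently $\Lambda^m\oK_0\otimes\cO_D(D)$ is an ample
bundle on $D$. By (\ref{layer}), the base locus of $\cO(1)$ lies in the
projectivization of this bundle.

The Zariski--Fujita theorem \cite{Fujita} states that a line bundle on a
projective variety which is ample on its base locus has a globally generated
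positive power. So some $\cO(\nu)$ defines a morphism from $\PP(\cP)$ to a
projective space, and $U$ is the preimage of the complement of the hyperplane
$a^\nu=0$. This gives a proper morphism $\phi:U\to\mathbb{A}^N$.

\smallskip\noindent{\it Step 2: the fibers of $\phi$ have dimension at most one.}
On $U$ the section $a$ trivializes $\cO(1)$, so we have a tautological map
$\pi^*\cP\to\cO_U$. Its restriction to $\Lambda^mW_0$ is a morphism
$\alpha:U\to(\Lambda^mW_0)^*$ with $\alpha(a)=1$. The map $\pi:U\to X$ is affine.
By (\ref{layer}), the map $(\pi,\alpha)$ is a closed embedding over $X\setminus D$.

Let $Z\subset U$ be a complete closed subscheme with $H^0(\cO_Z)=\C$. Then $\alpha$
is a nonzero constant on $Z$. Hence $\pi|_Z$ is finite and is a closed embedding
over $X\setminus D$. Let $\xi\subset D$ be the zero scheme of the map
$\Lambda^m\oK_0\to\cO_D$ given by this constant. By Lemma \ref{count} and (B2),
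$\xi$ contains no subscheme of length $m+1$. Thus $\xi$ is finite of length at most
$m$. By (\ref{dies}),
\begin{equation}\label{xi}
\mbox{the morphism }\ Z\cap\pi^{-1}(D)\to D\ \mbox{ factors through the scheme }\xi.
\end{equation}
So the ample divisor $\pi^*D$ meets $Z$ in a finite set, and $\dim Z\leq1$. This
applies in particular to the reduced irreducible components of the fibers of
$\phi$.

\smallskip\noindent{\it Step 3: construction of a test curve.}
Suppose that $H^1(U,\pi^*\cF)\neq0$. Then the coherent sheaf $R^1\phi_*\pi^*\cF$ is
nonzero. By Step 2 the functor $R^1\phi_*$ is right exact, so $\pi^*\cF$ has nonzero
$H^1$ on some scheme-theoretic fiber of $\phi$. Among the closed subschemes $Z$ of
this fiber with $H^1(Z,\pi^*\cF)\neq0$, choose a minimal one.

Dividing $\cO_Z$ by a subsheaf of finite length does not change this group. So $Z$
has pure dimension one and no embedded points. Next let $h\in H^0(\cO_Z)$, and let
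$\lambda$ be an eigenvalue of $h$ acting on $H^1(Z,\pi^*\cF)$. The cokernel of
$h-\lambda$ is nonzero, and it equals $H^1$ of $\pi^*\cF$ on the subscheme
$\{h=\lambda\}$. Minimality gives $h=\lambda$. Thus $H^0(\cO_Z)=\C$, and Step 2
applies to $Z$.

Let $E$ be the scheme-theoretic image of $Z$ in $X$. Then
$\cO_E\subseteq\pi_*\cO_Z$, with equality outside the finite set $E\cap D$. It
follows that $E$ is a curve, that $H^0(\cO_E)=\C$, and that $H^1(E,\cF|_E)$ maps
onto $H^1(Z,\pi^*\cF)\neq0$.

Finally, suppose that $\sigma\in H^0(\cO_X(D))$ vanishes on $\xi$. By (\ref{xi}) its
pullback to $Z$ is divisible by $s$, which is a nonzerodivisor on $Z$. The quotient
lies in $H^0(\cO_Z)=\C$, so $\sigma|_E\in\C\,s|_E$. Such sections $\sigma$ form a
subspace of codimension at most $m$. Hence $H^0(\cO_X(D))\to H^0(\cO_E(D))$ has rank
at most $m+1\leq\mu+1$. So $E$ is a test curve with $H^1(E,\cF|_E)\neq0$, contrary
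to the assumption that $\cF$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The average size of the layers is at most $\mu+1/2$, so at least $t/(2\mu+2)$ of
them are small. We may assume that this number exceeds $u$. Removing a layer that
is not small preserves the bound on the average. By Lemma \ref{deletion}, applied
to these layers one at a time, it suffices to prove the vanishing after all of them
have been removed.

Consider a remaining layer $\cP_{i,m}$, and let $\cF$ be the product of all other
factors. Multiplication by $\sigma\in H^0(\cO_D(iD))$ induces a map
$\cN_0\to\cN_i$. It therefore induces a map $\cP_{0,m}\to\cP_{i,m}$, which sends
$w_1\wedge\cdots\wedge w_m$ to $\sigma w_1\wedge\cdots\wedge\sigma w_m$. By Lemma
\ref{deletion} and (B3), the images of $H^1(\cF\otimes\cP_{0,m})$ under these maps
span $H^1(\cF\otimes\cP_{i,m})$. So we may replace $\cP_{i,m}$ by $\cP_{0,m}$.

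After doing this for each layer and renumbering, we are left with the bundle
\[
\cG_{j_0}\otimes\cP_{0,m_1}\otimes\cdots\otimes\cP_{0,m_{t'}},
\qquad t'\geq t/(2\mu+2),
\]
in which all layers are small and at least one of $\cG_{j_0}$ and $\cP_{0,m_1}$ is
good. Put $\cF_0=\cG_{j_0}\otimes\cP_{0,m_1}\otimes\cdots\otimes\cP_{0,m_u}$. All its
factors are globally generated away from $D$, so $\cF_0$ is good by Lemma
\ref{curves}(3). Only finitely many bundles $\cF_0$ arise in this way.

Fix a basis of $\Lambda^mW_0$ for each $m\leq\mu$, and let $b$ be the total number of
basis elements. Choose $\nu$ so that the conclusion of Lemma \ref{nilpotence} holds
for all these elements and all the bundles $\cF_0$. By repeated use of Lemma
\ref{deletion}, $H^1$ of our bundle is spanned by the images of $H^1(\cF_0)$ under
tensoring with products $a_{u+1}\otimes\cdots\otimes a_{t'}$ of basis elements. If
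$t'-u\geq b\nu$, then some basis element $a$ occurs at least $\nu$ times in each such
product. Up to a permutation of the factors, the corresponding map factors through
tensoring with $a^{\otimes\nu}$, and so it is zero.
\end{proof}

\section{Arbitrary varieties and projective spaces}
It remains to choose $\mu$ and to identify the good bundles. For an arbitrary
variety we take $\mu$ so small that no test curve has $H^1(\cO_E)\neq0$.

\begin{proof}[Proof of Theorem \ref{limit}]
Write $\gamma=\gamma(X,A)$. Choose $c$ such that $H=cA$ is very ample, and put
$e=c\gamma$. For large $k$ take $D\in|kH|$ as in Section 4, and let $\mu=ek-e^2$.
Since $\mu+1<e(k+1)-\binom e2$, Lemma \ref{curves}(1) shows that every test curve
$E$ satisfies $H\cdot E<e$. Thus $A\cdot E<\gamma$, and $H^1(\cO_E)=0$. By Lemma
\ref{curves}(3), every globally generated bundle is good.

Write $d=d_0+tck$, where $d_0$ lies in a fixed set of $ck$ consecutive integers for
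which $B=L_{d_0}$ satisfies (B1)--(B3). Then $L_d=B_t$, and every $\cG_{j_0}$ is
good. Theorem \ref{main} and (\ref{pieces}) give
$H^1(\Lambda^j\cK_{L_d}\otimes L_d)=0$ for $j\leq t\mu$ and $d\gg0$. By Lemma
\ref{criterion},
\[
\liminf_{d\to\infty}\frac{\ind(L_d)}{d}\geq\frac{\mu}{ck}=\gamma-\frac{e^2}{ck}.
\]
Letting $k$ grow, we see that the lower limit is at least $\gamma$.

The upper bound comes from \cite[Theorem 1.1]{EGHP}. That theorem says that if an
embedding of $X$ satisfies $N_p$ with $p\geq1$, and $\Pi$ is a linear space with
$\dim\Pi\leq p$ and $\dim(X\cap\Pi)\leq1$, then the ideal sheaf of $X\cap\Pi$ in
$\Pi$ is $2$-regular. In particular, $H^1(\cO_{X\cap\Pi})=0$.

Fix a curve $E$ with $A\cdot E=\gamma$ and $H^1(\cO_E)\neq0$, and let $\Pi$ be its
span in the embedding by $L_d$. For large $d$ the sheaf $\mathcal{I}_E\otimes L_d$ is
globally generated, so $X\cap\Pi=E$ as schemes. Therefore
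$\ind(L_d)<\dim\Pi=\gamma d+O(1)$.
\end{proof}

On projective space we allow plane cubics as test curves. The exact bound then
comes from a count on these cubics.

\begin{proof}[Proof of Theorem \ref{veronese}]
By \cite{OP} the index is at most $3d-3$. By Lemma \ref{criterion} it is enough to
show that $H^1(\Lambda^j\cK_{\cO(d)}\otimes\cO(d))=0$ for $j\leq3d-2$ and $d\gg0$.

In Section 4 take $H=\cO(1)$, $e=3$, a large $k\geq4$, and $\mu=3k$. Write
$d=d_0+tk$, where $d_0$ lies in a fixed set of $k$ consecutive integers for which
$B=\cO(d_0)$ satisfies (B1)--(B3). We claim that
\begin{equation}\label{good}
\cG_{j_0}\mbox{ is good for }j_0\leq3d_0-2,\quad\mbox{and}\quad
\cP_{0,m}\mbox{ is good for }m\leq3k-1.
\end{equation}

Let $E$ be a test curve. If $H^1(\cO_E)=0$, then both bundles have vanishing $H^1$ on
$E$ by Lemma \ref{curves}(3). Assume that $H^1(\cO_E)\neq0$. Since $3k+1<4k-2$, Lemma
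\ref{curves}(1) gives $\deg E\leq3$, and so $E$ is a plane cubic by Lemma
\ref{curves}(2). Its dualizing sheaf is trivial. By duality, we must show that
neither bundle has a nonzero map to $\cO_E$. There are two cases.
\begin{enumerate}
\item Let $\cG_{j_0}\to\cO_E$ be a nonzero map. By (\ref{koszul}) and the equality
$H^0(\cO_E)=\C$, it is given by a nonzero functional on $\Lambda^{j_0+1}H^0(B)$ that
vanishes on $\Lambda^{j_0+1}\cK_B|_E$. Forms of degree $d_0$ restrict to a space of
dimension $3d_0$ on a plane cubic. Hence $j_0+1\geq3d_0$ by Lemma \ref{count}.

\item Let $\cP_{0,m}\to\cO_E$ be a nonzero map, where $m\leq\mu$. The space
$\Lambda^mW_0$ generates $\cP_{0,m}$ away from $D$, and $E$ has no associated points
on $D$. So the map restricts to a nonzero functional on $\Lambda^mW_0$. By
(\ref{dies}), this functional vanishes on $\Lambda^m\oK_0|_{E\cap D}$. The scheme
$E\cap D$ has length $3k$. Hence $m\geq3k$ by (B2) and Lemma \ref{count}.
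\end{enumerate}
This proves (\ref{good}).

Now let $j\leq3d-2$, and consider one of the bundles (\ref{pieces}). We have
\[
j_0+m_1+\cdots+m_t\leq(3d_0-2)+3kt.
\]
So either $j_0\leq3d_0-2$, or $m_l\leq3k-1$ for some $l$. Moreover,
$m_1+\cdots+m_t\leq t(\mu+1/2)$ as soon as $t\geq6d_0$. By (\ref{good}) and Theorem
\ref{main}, every bundle (\ref{pieces}) has vanishing $H^1$ when $t$ is large. The
same is then true of $\Lambda^j\cK_{\cO(d)}\otimes\cO(d)$.
\end{proof}

\begin{remark}{\rm
We have no bound on the exponent $\nu$ in Lemma \ref{nilpotence}, so the proof does
not give an explicit value of $d(n)$. It says nothing about Conjecture \ref{OP-conj}
for $d<d(n)$. Likewise, Corollary \ref{mukai} does not cover small $p$ or polarized
varieties of girth one.}
\end{remark}

\end{document}
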